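\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{discussion}[theorem]{Discussion}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\gC}{\mathfrak C}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gr}{\mathfrak r}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bu}{\mathbf u}
\newcommand{\bS}{\mathbf S}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Dg}{\mathrm{Dg}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ird}{\mathrm{ird}}
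\newcommand{\aut}{\mathrm{aut}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\stage}[1]{\smallskip\noindent\underline{Stage #1}:}
\renewcommand{\thesubsection}{\thesection\Alph{subsection}}

\begin{document}

\title{The exact recounting of types in dependent theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f^{\aut}_T(\lambda)$ be the number of complete types, up to conjugacy, over a saturated model of $T$ of cardinality $\lambda=\lambda^{<\lambda}$. For dependent $T$ and large $\lambda=\aleph_\alpha$, Shelah proved that this number is at most $|\alpha|^{|T|}$. He conjectured that for dependent unstable $T$ it is eventually equal to $|\alpha|^{<\kappa}$, for a cardinal $\kappa\le|T|^+$ depending only on $T$. We prove the conjecture and show that $\kappa$ is $\kappa_{\ird}(T)$, the cardinal which counts independent orders. Equality holds as soon as $|\alpha|\ge 2^{|T|}$, and it holds up to an added term $2^{|T|}$ for every $\lambda>|T|$. In particular a strongly dependent theory has at most $|\alpha|+2^{|T|}$ conjugacy classes. The main step is that honest definitions can be chosen so as to preserve commutation with suitable pairs of coheirs.
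\end{abstract}

\maketitle
\setcounter{section}{-1}

\section*{Annotated content}

\noindent\S0\quad Introduction

\smallskip\noindent\S1\quad Ultrafilters on external sets

[We set up limits, commutation and dual pairs, and collect three consequences of dependence.]

\smallskip\noindent\S2\quad Honest definitions which commute

[A limit along an ultrafilter commuting with a family of dual pairs is an honest limit along another such ultrafilter.]

\smallskip\noindent\S3\quad Decomposing external sets

[Every external set is a limit of tame subsets, along finitely many indiscernible sequences and ultrafilters on sets of bounded size.]

\smallskip\noindent\S4\quad The recounting

[The cofinalities of a coheir yield independent orders, and they determine the type up to boundedly many possibilities. We then prove the matching lower bound.]

\smallskip\noindent\S5\quad Concluding remarks

\section{Introduction}

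\subsection{What is proved here}\

Throughout, $T$ is a complete dependent theory. For $\lambda=\lambda^{<\lambda}>|T|$, let $f^{\aut}_T(\lambda)$ be the number of orbits of $\mathrm{Aut}(M)$ on $\bS^1(M)$, where $M$ is the saturated model of cardinality $\lambda$. Write $\lambda=\aleph_\alpha$.

The recounting theorem of \cite[\S(5B)]{Sh950} bounds the number of orbits on $\bS^\theta(M)$ by $2^{<\mu}+|\alpha|^\theta$, when $\theta\ge|T|$ and $\lambda\ge\mu\ge\beth_\omega+\theta^+$. For unstable $T$ the lower bound given there is $|\alpha+1|$. Conjecture 1.6(2) of that paper says that for dependent unstable $T$ there is $\kappa\le|T|^+$ such that $f^{\aut}_T(\aleph_\alpha)=|\alpha|^{<\kappa}$ for all large enough $\alpha$. It refers the reader to the number of independent orders, from \cite[Ch.~III]{Shc}, which we now define.

\begin{definition}\label{ird}
Let $\bar x$ have length $\varepsilon$. A \emph{pattern of depth $\nu$} in $\bar x$ consists of formulas $\varphi_\xi(\bar x,y_\xi)$ and tuples $b_{\xi,i}$ in the monster model $\gC$, for $\xi<\nu$ and $i<\omega$, such that for every $\eta:\nu\to\omega$ some $\bar d$ satisfies
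\[
\gC\models\varphi_\xi(\bar d,b_{\xi,i})\iff i<\eta(\xi)\qquad(\xi<\nu,\ i<\omega).
\]
Let $\kappa^\varepsilon_{\ird}(T)$ be the least cardinal, possibly finite, which is not the depth of a pattern in $\bar x$. Let $\kappa_{\ird}(T)=\kappa^1_{\ird}(T)$.
\end{definition}

If $\theta\ge|T|+|\varepsilon|$ then $\kappa^\varepsilon_{\ird}(T)\le\theta^+$, because a formula occurring infinitely often in a pattern has the independence property.

We use the version of conjugacy from \cite[\S(1A)]{Sh950} which needs no assumption on cardinal arithmetic.

\begin{definition}
For $p\in\bS^\varepsilon(M)$, let $M_{[p]}$ be $M$ expanded by all the relations $\{b:\varphi(\bar x,b)\in p\}$. We write $p_1\equiv_\lambda p_2$ if the isomorphism player wins the Ehrenfeucht--Fra\"\i ss\'e game of length $\lambda$ between $M_{[p_1]}$ and $M_{[p_2]}$. When $\|M\|=\lambda$, this says exactly that $p_1,p_2$ are conjugate.
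\end{definition}

\begin{theorem}[Exact recounting]\label{main}
Assume $\theta\ge|T|$, $1\le\varepsilon\le\theta$, $\lambda>\theta$ is regular, and $M\models T$ is $\lambda$-saturated. Let $\gr$ be the set of regular cardinals $\kappa$ with $\theta<\kappa<\lambda$. Let $\mathbf n$ be the number of subsets of $\gr$ of cardinality $<\kappa^\varepsilon_{\ird}(T)$. Then
\[
\mathbf n\ \le\ |\bS^\varepsilon(M)/{\equiv_\lambda}|\ \le\ \mathbf n+2^\theta .
\]
\end{theorem}

\begin{conclusion}\label{conc}
Assume $\lambda=\aleph_\alpha=\lambda^{<\lambda}>|T|$.

\noindent 1) $f^{\aut}_T(\lambda)+2^{|T|}=|\alpha|^{<\kappa_{\ird}(T)}+2^{|T|}$.

\noindent 2) If $T$ is unstable and $|\alpha|\ge2^{|T|}$, then $f^{\aut}_T(\lambda)=|\alpha|^{<\kappa_{\ird}(T)}$. So Conjecture 1.6(2) of \cite{Sh950} holds.

\noindent 3) If $T$ is strongly dependent, then $f^{\aut}_T(\lambda)\le|\alpha|+2^{|T|}$.

\noindent 4) Let $T$ be countable and unstable, and $\alpha\ge\omega$. If there is a pattern of depth $\aleph_0$ in one variable, then $f^{\aut}_T(\lambda)=|\alpha|^{\aleph_0}$. Otherwise $|\alpha|\le f^{\aut}_T(\lambda)\le|\alpha|+2^{\aleph_0}$.
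\end{conclusion}

\begin{discussion}
Why is the upper bound delicate? A type can determine cofinalities which its realizations do not see. In a saturated algebraically closed valued field, take a chain of $\lambda$ balls with empty intersection, whose radii approach a cut of the value group. The chain generates a type. A realization adds no new value, yet the cofinality of the \emph{other} side of the cut is a conjugacy invariant. This cofinality appears only after quantifying over $M$. A priori each further quantifier might reveal a new one.

We show that this does not happen. An indiscernible sequence in $M$ gives two coheirs of its average type, one from each side. Theorem \ref{honest} implies that if a coheir of $p$ commutes with both, then no set definable in $M_{[p]}$ separates them. The cofinalities for which commutation fails give a pattern.
\end{discussion}

\subsection{Relation to earlier work}\

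The general plan is Shelah's \cite{Sh900,Sh950}: expand $M$ to a structure which is homogeneous over a bounded set together with some indiscernible sequences. We also adapt three of his arguments. Claim \ref{decide} is the partition argument of \cite[\S8]{Sh950}. Claim \ref{boundary} is a form of his bound on the number of active steps in a decomposition. Claim \ref{extract} is the extraction of indiscernibles along a club in \cite[\S(5A)]{Sh950}. We prove the versions we need, and quote no result of these two papers.

The second coheir of an average type is closely related to the dual cofinality of \cite{Sh715}. Commutation is used as a form of orthogonality by Simon \cite{Si13,Si15}, and Claims \ref{diag}(2) and \ref{base} are variants of arguments in \cite[\S\S1,2]{Si15}. Chernikov and Simon \cite[\S1]{CS} conjectured that an honest definition can be found with parameters in a Morley sequence of any given coheir. Theorem \ref{honest} is in that spirit, though it does not prove their conjecture. Other continuations of \cite{Sh900,Sh950} concern finite diagrams \cite{KLS} and a different decomposition of types \cite{Si20}. They do not compute $f^{\aut}_T$.

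\subsection{Notation and quoted facts}\

\begin{convention}
We fix $\theta,\lambda,\gr$ and $M\prec\gC$ as in Theorem \ref{main}. \emph{Small} means of cardinality $<\lambda$. Lower case letters denote finite tuples, from $M$ unless said otherwise; only $\bar x$ and $\bar d$ may be infinite.

\emph{Definable} means definable in $M$ with parameters. An \emph{instance} of a formula $\chi(y,z)$ is a set $\chi(M,z)$ with $z$ from $M$. A set $X\subseteq M^n$ is \emph{external} if $X=\rho(M,e)$ for some formula $\rho$ and some $e$ from $\gC$. A family $\langle R_t\rangle$, indexed by the tuples $t$ of a given length, is external if $\{(c,t):c\in R_t\}$ is.
\end{convention}

Besides standard properties of dependent formulas, we use the following.

\begin{fact}\label{facts}
1) {\rm(\cite{Sh783})} Projections of external sets are external.

\noindent 2) {\rm(\cite[\S1]{CS})} For every external $X$ there is a formula $\chi$ such that each finite subset of $X$ is included in an instance of $\chi$ which is included in $X$. We call such a $\chi$ \emph{honest for} $X$.

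\noindent 3) {\rm(\cite[Theorem 3.30 and the remark after it]{Si13})} Suppose $I_1+I_2+I_3$ is indiscernible, $I_1,I_3$ are infinite, and $I_1+I_3$ is indiscernible over $c$. If $\sigma(-,c)$ holds on $I_1$, then it holds for all but finitely many members of $I_2$.
\end{fact}

By compactness, part (3) has the following finite form.
\begin{enumerate}
\item[$\boxplus$] For every formula $\sigma$ there are $k\ge1$ and a finite set of formulas $\Delta$ with this property. Let $\bar a,\bar b,\bar a'$ be sequences of $k$ tuples each. If $\bar a\bar b\bar a'$ is $\Delta$-indiscernible, $\bar a\bar a'$ is $\Delta$-indiscernible over $c$, and $\sigma(a_1,c)$ holds, then $\sigma(b_i,c)$ holds for some $i$.
\end{enumerate}

\section{Ultrafilters on external sets}

We treat coheirs as quantifiers. Most later arguments consist of exchanging two adjacent quantifiers, or of replacing the innermost one.

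\subsection{Limits, commutation and duals}\

\begin{definition}
1) The letters $u,v,w,s,r,q$ denote ultrafilters of the Boolean algebra of external subsets of some $M^n$. We write $\forall^ut$, or ``for $u$-most $t$'', to say that the relevant set of $t$'s belongs to $u$. For an external family, let
\[
\lim\nolimits_uR_t=\{c:\forall^ut\ (c\in R_t)\}.
\]
This set is external: in a formula defining $R$, substitute for $t$ a realization of the type given by $u$ over $M$ and the parameters. Hence, by Fact \ref{facts}(1), whatever is defined from external sets using $\exists$, $\forall$ and the quantifiers $\forall^u$ is external.

\noindent 2) The product $u\otimes w$ is given by $\forall^ut\,\forall^wt'$, and $u^n$ is the $n$-th power. The empty product is allowed.

\noindent 3) $u,w$ \emph{commute} if $\forall^ut\,\forall^wt'$ and $\forall^wt'\,\forall^ut$ are equivalent on all external relations. They \emph{agree} if they contain the same definable sets.

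\noindent 4) $u$ \emph{lives on} $B\subseteq M$ if each member of $u$ contains a tuple from $B$. It is \emph{$\mu$-complete} if any fewer than $\mu$ of its members have a common point.
\end{definition}

The ultrafilters commuting with a given $w$ include the principal ones, and are closed under products and projections. If $w,w'$ agree, so do $u\otimes w$ and $u\otimes w'$. For finite $\Delta$ and fixed $c$, $u^n$-most sequences are $\Delta$-indiscernible over $c$.

\begin{observation}\label{comm}
Let $w$ be $\mu$-complete, with $\mu$ infinite. Let $U$ be an ultrafilter on a set $J$ with $|J|<\mu$, and let $u_j$ commute with $w$ for each $j\in J$. Then $u=\{Z:\forall^Uj\ (Z\in u_j)\}$ commutes with $w$. In particular, $w$ commutes with every ultrafilter living on a set of cardinality $<\mu$.
\end{observation}

\begin{proof}
Suppose $R_t\in u$ for $w$-most $t$. Choose $t^*$ with $R_{t^*}\in u$ such that, for each $j$, $R_{t^*}\in u_j$ iff $\forall^wt\,(R_t\in u_j)$. Then $\lim_wR_t\in u_j$ for $U$-most $j$, so $\lim_wR_t\in u$. One implication suffices, as we are comparing ultrafilters. For the last assertion take the $u_j$ principal.
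\end{proof}

For a formula $\rho(m,a,z)$, let $\Dg_N(m_1,\dots,m_N;a_1,\dots,a_N)$ be the formula
\[
\exists z\Big[\bigwedge_{i<j}\rho(m_j,a_i,z)\wedge\bigwedge_j\neg\rho(m_j,a_j,z)\Big].
\]
A \emph{shuffle} of $u^N$ and $w^N$ is obtained by interleaving their quantifiers, keeping the order within each.

\begin{claim}\label{diag}
1) For every $\rho$ there is $N$ such that $\neg\Dg_N$ belongs to every product $u^N\otimes w^N$. This holds whether the variables are quantified in increasing or in decreasing order of their indices.

\noindent 2) If for each $N$ all shuffles of $u^N$ and $w^N$ agree, then $u,w$ commute.
\end{claim}

\begin{proof}
1) Let $n$ exceed the VC-dimension of $\rho(m,a;z)$, and let $N=2n$. Let $\bar m,\bar a$ in $\gC$ realize the type given by the product. The type of $(m_{j_1},\dots,m_{j_n},a_{i_1},\dots,a_{i_n})$ does not depend on the increasing sequences of indices.

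Given $S\subseteq\{1,\dots,n\}$, put $i_l=2l-1$. Put $j_l=2l$ for $l\in S$, and $j_l=2l-1$ otherwise. A witness $z$ for $\Dg_N$ would satisfy $\rho(m_{j_l},a_{i_l},z)$ iff $l\in S$. So the pairs $(m_l,a_l)$, $l\le n$, would be shattered.

2) Suppose $\forall^wa\,\forall^um\,\rho(m,a,e)$ and $\forall^um\,\forall^wa\,\neg\rho(m,a,e)$, with $e$ from $\gC$. Then $\Dg_N$ belongs to the shuffle with order $m_1,a_1,m_2,a_2,\dots$, contradicting part (1).
\end{proof}

\begin{definition}
1) A \emph{dual pair} is a pair of ultrafilters which commute and agree.

\noindent 2) Let $I$ be an indiscernible sequence in $M$ of length $\kappa\in\gr$. Let $q_I$ consist of the external sets which include an end segment of $I$. Let $q_I^*$ consist of the external sets which, for some small $A\subseteq M$, contain every realization in $M$ of the average type $\Av(I,A)$.

\noindent 3) $\cQ_\kappa$ is the set of all $q_I$ and $q_I^*$ with $I$ of length $\kappa$.
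\end{definition}

\begin{claim}\label{dual}
1) If $(w,w^*)$ is a dual pair, then $w^n$ forms a dual pair with $(w^*)^n$ taken in the reverse order of variables.

\noindent 2) $(q_I,q_I^*)$ is a dual pair of ultrafilters. The first is $\kappa$-complete and lives on $I$. The second is $\lambda$-complete.

\noindent 3) If $\kappa\ne\kappa'$, then members of $\cQ_\kappa$ commute with members of $\cQ_{\kappa'}$.
\end{claim}

\begin{proof}
1) In front of a definable relation, replace the innermost $\forall^w$ by $\forall^{w^*}$. Move it outward past the remaining quantifiers $\forall^w$, and repeat.

2) The assertions on $q_I$ follow from dependence and the regularity of $\kappa$. Suppose neither $Z$ nor its complement is in $q^*_I$. Then we can choose $b_n$ in $M$ realizing $\Av(I,I\cup\{b_l:l<n\})$, alternately in $Z$ and outside $Z$. This sequence is indiscernible, contradicting dependence. By saturation and the regularity of $\lambda$, $q_I^*$ is $\lambda$-complete. It clearly agrees with $q_I$, and they commute by \ref{comm}.

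3) By \ref{comm}, only the case of $q_I^*$ and $q_J^*$ remains. In a shuffle of their powers, remove the star from the innermost quantifier. Move that quantifier outward past all the starred ones, using \ref{comm}, and repeat. We reach the reversed shuffle of powers of $q_I$ and $q_J$. Since $q_I,q_J$ commute, all the original shuffles agree. Now apply \ref{diag}(2).
\end{proof}

\subsection{Three consequences of dependence}\

Let $F$ be a proper filter, either of external subsets or of arbitrary subsets of $M^n$. A set $B$ is \emph{positive} if its complement is not in $F$. In that case $F+B$ is the filter generated by $F$ and $B$. We say $B$ \emph{decides} $Z$ if $Z$ or its complement is in $F+B$.

\begin{claim}\label{decide}
Let $B$ be positive and external, and let $\rho$ be a formula. There is a partition of $B$ into finitely many positive external sets, such that each $\rho(M,e)$, with $e$ from $\gC$, is decided by one of them.
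\end{claim}

\begin{proof}
Choose $e_1,\dots,e_k$, with $k$ maximal, such that the sets $\rho(M,e_i)$ cut $B$ into $2^k$ positive pieces. Dependence bounds $k$. These pieces are as required.
\end{proof}

\begin{claim}\label{base}
Every $Z\in u$ includes a member of $u$ of the form $\lim_{u^n}\psi(M,\bar m)$, where $\psi$ has parameters from $M$.
\end{claim}

\begin{proof}
Choose a finite $\Delta$ such that $Z$ has boundedly many alternations on $\Delta$-indiscernible sequences. Let $n$ bound the number of members of a sequence which a formula of $\Delta$ mentions. Call a finite sequence $\bar b$ \emph{admissible} if $\bar b\bar m$ is $\Delta$-indiscernible for $u^n$-most $\bar m$. The empty sequence is admissible.

If $\bar b$ is admissible, then $\bar b\bar m$ is also $\Delta$-indiscernible for $u^{n+1}$-most $\bar m$. So $V_{\bar b}=\{b':\bar bb'\text{ is admissible}\}$ belongs to $u$, and it has the required form. If no $V_{\bar b}$ is included in $Z$, then each of them meets both $Z$ and its complement. We can then build admissible sequences with arbitrarily many alternations, a contradiction.
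\end{proof}

\begin{claim}\label{uc}
Let $X=\lim_u\varphi(M,m)$. There are $k$ and external families $X_{\bar m}\subseteq X$ and $V_{\bar m}$ such that:
\begin{enumerate}
\item[(a)] $X=\lim_{u^k}X_{\bar m}$;
\item[(b)] $V_{\bar m}\in u^k$ for every $\bar m$;
\item[(c)] if $c\in X_{\bar m}$ and $\bar b\in V_{\bar m}$, then $\varphi(c,b_i)$ holds for some $i\le k$.
\end{enumerate}
\end{claim}

\begin{proof}
Take $k,\Delta$ from $\boxplus$ for $\sigma(m,c)=\varphi(c,m)$. Put
\begin{align*}
X_{\bar m}&=\{c:\varphi(c,m_1)\text{ and }\forall^{u^k}\bar m'\ (\bar m\bar m'\text{ is $\Delta$-indiscernible over }c)\},\\
V_{\bar m}&=\{\bar b:\forall^{u^k}\bar m'\ (\bar m\bar b\bar m'\text{ is $\Delta$-indiscernible})\}.
\end{align*}
For $u^k$-most $\bar m$ we have $V_{\bar m}\in u^k$. For the other $\bar m$, redefine $X_{\bar m}$ to be empty and $V_{\bar m}$ to be everything. Now (b) holds, (c) follows from $\boxplus$, and together they give $X_{\bar m}\subseteq X$. Each $c\in X$ lies in $X_{\bar m}$ for $u^k$-most $\bar m$, so (a) holds.
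\end{proof}

\section{Honest definitions which commute}

We now show that quantifying over $M$ creates no new failure of commutation with dual pairs.

\begin{hypothesis}\label{hyp}
$\cQ$ is a set of $\theta^+$-complete ultrafilters, and each $w\in\cQ$ forms a dual pair with some $w^*\in\cQ$. Let $\cK$ be the set of ultrafilters which commute with all members of $\cQ$. A set is \emph{good} if it equals $\lim_u\varphi(M,m)$ for some formula $\varphi$ and some $u\in\cK$.
\end{hypothesis}

Parameters from $M$ in $\varphi$ can be absorbed into $u$, using a principal ultrafilter. Definable sets are good. Using products, Boolean combinations of good sets are good.

\begin{theorem}\label{honest}
If $X$ is good, then there are a formula $\chi$ and $r\in\cK$ such that $X=\lim_r\chi(M,z)$, and $\chi(M,z)\subseteq X$ for $r$-most $z$. Consequently, every set which is first order definable from good sets is good.
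\end{theorem}

The second assertion follows from the first, since the projection of $X$ is the $r$-limit of the projections of the sets $\chi(M,z)$.

\subsection{Finding ultrafilters in $\cK$}\

Call a filter $F$ of external sets \emph{$\cQ$-closed} if it has the following property. Whenever $w\in\cQ$ and $\langle Z_a\rangle$ is an external family with $\lim_wZ_a\notin F$, there are at most $\theta$ members of $w$ such that $Z_a\notin F$ for every $a$ in their intersection.

\begin{claim}\label{extend}
1) Every proper $\cQ$-closed filter $F$ extends to a member of $\cK$.

\noindent 2) Let $s\in\cK$, and let $\langle W_t\rangle$ be an external family with $W_t\ne\emptyset$ for $s$-most $t$. Then some $s'\in\cK$ projects to $s$ and contains $\{(t,b):b\in W_t\}$.
\end{claim}

\begin{proof}
1) Choose a family $J$ of at most $\theta$ positive sets which contains the whole space and is closed in this sense: for each $B\in J$ and each formula, $J$ contains the pieces of a partition of $B$ as in \ref{decide}. For external $Z$, let $O_Z$ be the set of $B\in J$ which decide $Z$. Every member of $J$ has a subset in $O_Z$, and $O_Z$ is closed downward in $J$. So some ultrafilter $U$ on $J$ contains all the $O_Z$. Then
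\[
u=\{Z:\forall^UB\ (Z\in F+B)\}
\]
is an ultrafilter extending $F$.

Let $w\in\cQ$. Suppose that $Z_a\in u$ for $w$-most $a$, but $Z=\lim_wZ_a\notin u$. For each $B\in J$ with $Z\notin F+B$, apply closedness to the unions of the $Z_a$ with the complement of $B$. This gives at most $\theta$ members of $w$ on whose intersection $Z_a\notin F+B$. By $\theta^+$-completeness, a single $a$ works for all such $B$ and also has $Z_a\in u$. But such $B$ form a member of $U$, a contradiction.

2) Let $F$ consist of the external $Z$ such that $\forall^st\,\forall b\in W_t\ ((t,b)\in Z)$. For an external family $\langle Z_a\rangle$, the set $\{a:Z_a\in F\}$ is external. If it belongs to $w\in\cQ$, then exchanging $\forall^w$ and $\forall^s$ gives $\lim_wZ_a\in F$. So $F$ is $\cQ$-closed, and part (1) applies.
\end{proof}

\subsection{Uniform subsets}\

For the rest of this section fix $X=\lim_u\varphi(M,m)$ with $u\in\cK$. We may assume $X\neq\emptyset$.

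\begin{definition}
1) A definable set $Y$ is \emph{$k$-uniform} if $Y\subseteq\bigcup_{i\le k}\varphi(M,m_i)$ for $u^k$-most $\bar m$. This implies $Y\subseteq X$.

\noindent 2) A \emph{level} consists of $\emptyset$ and all the $k$-uniform instances of $\chi$, for one formula $\chi$ and one $k$. There are at most $\theta$ levels, and each has an external set of parameters.

\noindent 3) An external family $\langle R_t\rangle$ is \emph{bounded} if there is a level such that each $R_t$ is included in a member of that level.

\noindent 4) $\cH$ is the family of external sets which are included in $\lim_sR_t$ for some $s\in\cK$ and some bounded $\langle R_t\rangle$.
\end{definition}

Using products, we see that $\cH$ is an ideal. Our goal is to prove $X\in\cH$.

\begin{claim}\label{tower}
For every level there is another level, such that each finite union of members of the first is included in a member of the second. In particular, some level has a member including any given finite subset of $X$.
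\end{claim}

\begin{proof}
Let $D$ be the set of $z$ for which $\chi(M,z)$ is $k$-uniform. It is a $u^k$-limit of instances of one formula, so \ref{uc} gives $k'$ and sets $D_{\bar m}\subseteq D$. A finite $D_0\subseteq D$ is included in some $D_{\bar m}$. Apply Fact \ref{facts}(2) to $\{(z,\bar m):z\in D_{\bar m}\}$. We get $D'$ with $D_0\subseteq D'\subseteq D_{\bar m}$, an instance of a formula not depending on $D_0$. By clauses (b) and (c) of \ref{uc}, the set $\bigcup_{z\in D'}\chi(M,z)$ is $kk'$-uniform. It too is an instance of a fixed formula.

For the last assertion, note that singletons from $X$ are $1$-uniform.
\end{proof}

\begin{claim}\label{meet}
If $s\in\cK$ and $X\in s$, then $s$ contains a member of $\cH$.
\end{claim}

\begin{proof}
Let $\cF$ be a level as in the last assertion of \ref{tower}, and let $n$ exceed its VC-dimension. Call $S\subseteq\{1,\dots,n\}$ \emph{attained} if for $s^n$-most $\bar c$ some $Z\in\cF$ has $\{i:c_i\in Z\}=S$. The full set is attained, and some set is not. So there are an attained $S$ and $l\in S$ such that $S\setminus\{l\}$ is not attained. Fix $c_1,\dots,c_{l-1}$ so that both statements hold for the remaining quantifiers.

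For $t=(c_{l+1},\dots,c_n)$, let $R_t$ be the intersection of all $Z\in\cF$ such that $c_i\in Z\Leftrightarrow i\in S$ for all $i\ne l$. If there is no such $Z$, let $R_t=\emptyset$. This family is bounded, and $\forall^sc_l\,\forall^{s^{n-l}}t\ (c_l\in R_t)$.
\end{proof}

\begin{claim}\label{list}
There is a set $\Lambda$ of at most $\theta$ pairs $(s,\langle R_{t,b}\rangle)$, with $s\in\cK$ in the variable $t$ and $\langle R_{t,b}\rangle$ bounded, such that every member of $\cH$ is included in $\lim_sR_{t,b}$ for some pair in $\Lambda$ and some $b$.
\end{claim}

\begin{proof}
Suppose not. By induction on $\xi<\theta^+$ we choose $Y^\xi=\lim_{s_\xi}R^\xi_t$, with $s_\xi\in\cK$ and $R^\xi$ bounded. Let $\Lambda_\xi$ consist of the pairs $(s,R)$ such that:
\begin{itemize}
\item $s$ is a finite product of ultrafilters $s_\eta$, $\eta<\xi$;
\item $R$ is bounded, and is definable without parameters in $M$ expanded by the $R^\eta$ ($\eta<\xi$) and the parameter sets of the levels.
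\end{itemize}
Choose $Y^\xi$ witnessing that $\Lambda_\xi$ fails. Then $Y^\xi$ is not included even in a finite union of sets $\lim_sR_{t,b}$ coming from $\Lambda_\xi$, because such a union is again such a set.

Infinitely many $R^\xi$ are bounded by the same level. Let $\cF$ be given for that level by \ref{tower}, and let $n$ exceed the VC-dimension of $\cF$. Rename $n$ of these indices $1<\dots<n$. We choose $c_n,\dots,c_1$ in this order, so that the following holds for $j=n,\dots,0$.
\begin{enumerate}
\item[$(*)_j$] Let $S\subseteq\{1,\dots,n\}$, and let $s_{S,j}$ be the product of the $s_i$ with $i\in S$, $i\le j$, in decreasing order. For $s_{S,j}$-most $\bar t$ there is $Z\in\cF$ such that $R^i_{t_i}\subseteq Z$ for $i\in S$, $i\le j$, and $c_i\in Z\Leftrightarrow i\in S$ for $i>j$.
\end{enumerate}
The choice of $\cF$ gives $(*)_n$. Assume $(*)_j$ with $j\geq 1$. For $S$ not containing $j$, let $R^S_{\bar t}$ be the intersection of all $Z$ as in $(*)_j$, or $\emptyset$ if there is none. Treating $c_{j+1},\dots,c_n$ as the parameter $b$, we have $(s_{S,j},R^S)\in\Lambda_j$. So we can choose $c_j\in Y^j$ outside all the sets $\lim_{s_{S,j}}R^S_{\bar t}$. This gives $(*)_{j-1}$ when $j\notin S$. When $j\in S$, use that $c_j\in R^j_{t_j}$ for $s_j$-most $t_j$.

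By $(*)_0$, $\cF$ shatters $\{c_1,\dots,c_n\}$, a contradiction.
\end{proof}

\subsection{Eliminating limits along $\cQ$}\

The next two claims are where dual pairs are used. The first deals with definable families, and the second reduces external families to definable ones.

\begin{claim}\label{internal}
Let $v$ be a power of a member of $\cQ$, let $\psi(y,a,f)$ be a formula, and let $l\ge1$. There is a level with the following property. For every $f$ such that $\psi(M,a,f)$ is $l$-uniform for $v$-most $a$, the set $\lim_v\psi(M,a,f)$ is included in a member of this level.
\end{claim}

\begin{proof}
Replacing $u$ by $u^l$ and $\varphi$ by a disjunction, we may assume $l=1$. Let $\sigma(a;m,f)$ say that $\psi(M,a,f)\subseteq\varphi(M,m)$, and take $k,\Delta$ from $\boxplus$ for $\sigma$. By \ref{dual}(1) there is $\hat v$ which forms a dual pair with $v^k$ and commutes with $u$.

Fix $f$ as in the claim. Moving $\hat v$ to the innermost place and then replacing it by $v^k$, we see that on definable relations:
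\begin{align*}
\forall^{v^k}\bar a\ \forall^{\hat v}\bar a'\ \forall^{v^k}\bar b&\quad\text{is equivalent to}\quad\forall^{v^{3k}}\bar a\bar b\bar a',\\
\forall^{v^k}\bar a\ \forall^{\hat v}\bar a'\ \forall^um&\quad\text{is equivalent to}\quad\forall^um\ \forall^{v^{2k}}\bar a\bar a'.
\end{align*}
Hence we can fix $\bar a,\bar a'$ in $M$ such that:
\begin{enumerate}
\item[(i)] $\bar a\bar b\bar a'$ is $\Delta$-indiscernible for $v^k$-most $\bar b$;
\item[(ii)] the definable set $\Theta$ of those $m$ for which $\sigma(a_1;m,f)$ holds and $\bar a\bar a'$ is $\Delta$-indiscernible over $mf$ belongs to $u$.
\end{enumerate}
For $m\in\Theta$, clause (i) and $\boxplus$ give $\forall^va\ \sigma(a;m,f)$. So $\lim_v\psi(M,a,f)\subseteq\bigcap_{m\in\Theta}\varphi(M,m)$. This intersection is $1$-uniform by (ii). It is an instance of a formula depending only on $\psi$ and $\varphi$.
\end{proof}

\begin{claim}\label{stair}
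If $s\in\cK$, $w\in\cQ$ and $\langle R_{t,a}\rangle$ is bounded, then $\lim_s\lim_wR_{t,a}\in\cH$. Here $s$ is in the variable $t$ and $w$ is in the variable $a$.
\end{claim}

\begin{proof}
As above, we may assume that each nonempty $R_{t,a}$ is included in a $1$-uniform instance of a fixed formula $\chi$. We say ``uniform'' for ``$1$-uniform''. Put $Y^t=\lim_wR_{t,a}$.

\stage{A} Choose a formula $\rho$ and $e$ from $\gC$ such that, for $m,a,t$ from $M$,
\[
\rho(m,a;t,e)\iff R_{t,a}\subseteq\varphi(M,m).
\]
Form $\Dg_N$ from $\rho$, quantifying existentially over both of the last two places, with $N$ as in \ref{diag}(1).

Fix $t$. A \emph{position} of length $j\le N$ is a sequence $\pi=\langle(a_i,c_i,z_i):1\le i\le j\rangle$ such that $c_i\in R_{t,a_i}\subseteq\chi(M,z_i)$ and $\chi(M,z_i)$ is uniform. For $i\le j+1$, let $\Theta_i(m)$ say that $\chi(M,z_l)\subseteq\varphi(M,m)$ for all $l<i$. Note that $\Theta_i\in u$. Let $\Psi_\pi$ be the following formula over $M$, in the free variables $a_i,m_i$ with $j<i\le N$:
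\[
\forall m_1\dots m_j\Big[\bigwedge_{i\le j}\big(\Theta_i(m_i)\wedge\neg\varphi(c_i,m_i)\big)\to\Dg_N(\bar m;\bar a)\Big].
\]
Call $\pi$ \emph{winning} if
\[
\forall^{w^*}a_N\,\forall^um_N\ \dots\ \forall^{w^*}a_{j+1}\,\forall^um_{j+1}\ \Psi_\pi .
\]
\begin{enumerate}
\item[$(*)_1$] Every position of length $N$ is winning, and the empty position is not.
\end{enumerate}
[Why? For length $N$, the tuple $(t,e)$ witnesses $\Dg_N$. Indeed $\Theta_i(m_i)$ gives $\rho(m_i,a_l;t,e)$ for $l<i$, and $c_i$ witnesses $\neg\rho(m_i,a_i;t,e)$. For the empty position, use \ref{diag}(1) and the fact that $u$ commutes with $w^*$.]

\stage{B} Let $\pi$ be a non-winning position of maximal length, and call that length $j-1$. So $j\le N$. Write $\tau=(a_N,m_N,\dots,a_{j+1},m_{j+1})$, $n=N-j$ and $\hat w=(w^*\otimes u)^n$. Consider the definable sets
\[
Y_{\pi,\tau,a}=\big\{c:\forall m\,\big[\Theta_j(m)\wedge\neg\varphi(c,m)\to\Psi_\pi(\tau,a,m)\big]\big\},
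\]
where $a,m$ stand in the places of $a_j,m_j$.
\begin{enumerate}
\item[$(*)_2$] If $c\in Y^t$, then $\forall^{\hat w}\tau\ \forall^{w^*}a\ (c\in Y_{\pi,\tau,a})$.
\end{enumerate}
[Why? If $c\in R_{t,a}$, then $\pi$ extends to a position by a triple $(a,c,z)$. That position is winning, which says exactly that $\forall^{\hat w}\tau\,(c\in Y_{\pi,\tau,a})$. So for $c\in Y^t$ we have $\forall^wa\,\forall^{\hat w}\tau\,(c\in Y_{\pi,\tau,a})$. Now $w$ commutes with $w^*$ and with $u$, so we can move it innermost. There we can replace it by $w^*$, as the relation is definable.]
\begin{enumerate}
\item[$(*)_3$] $\forall^{\hat w}\tau\ \forall^{w^*}a\ (Y_{\pi,\tau,a}\text{ is uniform})$.
\end{enumerate}
[Why? Since $\pi$ is not winning and $\Theta_j\in u$, we have
\[
\forall^{\hat w}\tau\ \forall^{w^*}a\ \forall^um\ \big[\Theta_j(m)\wedge\neg\Psi_\pi(\tau,a,m)\big].
\]
The bracket implies $Y_{\pi,\tau,a}\subseteq\varphi(M,m)$.]

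\stage{C} As $u$ commutes with $w^*$, we can regroup $(\tau,a)$ as $(\bar m,\bar a)$, and $\hat w\otimes w^*$ as $u^n\otimes v$, where $v=(w^*)^{n+1}$. The formula defining $Y_{\pi,\bar m,\bar a}$ makes sense for any tuple $\pi$ of the right length, and does not mention $t$. Put
\[
R^j_{\pi,\bar m}=\lim\nolimits_vY_{\pi,\bar m,\bar a}
\]
if $Y_{\pi,\bar m,\bar a}$ is uniform for $v$-most $\bar a$, and $R^j_{\pi,\bar m}=\emptyset$ otherwise. By \ref{internal} this external family is bounded.

By $(*)_2$ and $(*)_3$, for every $t$ there are $j$ and $\pi$ with $Y^t\subseteq\lim_{u^{N-j}}R^j_{\pi,\bar m}$. For each $j$ this is an external condition on $(t,\pi)$. So one $j$ serves $s$-most $t$. By \ref{extend}(2), some $s'\in\cK$ projects to $s$ and contains the condition. Then
\[
\lim\nolimits_sY^t\subseteq\lim\nolimits_{s'\otimes u^{N-j}}R^j_{\pi,\bar m}\in\cH.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{honest}]
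Let $F=\{Z\text{ external}:X\setminus Z\in\cH\}$. We show that $F$ is $\cQ$-closed. By \ref{list}, it suffices to prove:
\begin{enumerate}
\item[$(*)$] Let $w\in\cQ$, let $\langle Y_a\rangle$ be external, and let $(s,R)\in\Lambda$. If the set $W_a=\{b:Y_a\subseteq\lim_sR_{t,b}\}$ is nonempty for $w$-most $a$, then $\lim_wY_a\in\cH$.
\end{enumerate}
Apply \ref{decide} to the filter on pairs $(a,b)$ given by $\forall^wa\,\forall b\in W_a$. We get finitely many external families $W^i_a\subseteq W_a$, each nonempty for $w$-most $a$. For every $c,t$ there is $i$ such that
\[
\forall^wa\ \forall b\in W^i_a\ (c\in R_{t,b})\qquad\text{or}\qquad\forall^wa\ \forall b\in W^i_a\ (c\notin R_{t,b}).
\]
Let $c\in\lim_wY_a$. One $i$ and one of the two alternatives serve $s$-most $t$. If it were the second, then exchanging $\forall^s$ and $\forall^w$ would give $a$ and $b\in W_a$ with $c\in Y_a\setminus\lim_sR_{t,b}$. That is impossible. Hence
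\[
\lim\nolimits_wY_a\subseteq\bigcup_i\lim\nolimits_s\lim\nolimits_wR^i_{t,a},
\]
where $R^i_{t,a}=\bigcap_{b\in W^i_a}R_{t,b}$, read as $\emptyset$ if $W^i_a=\emptyset$. These families are bounded, so $(*)$ follows from \ref{stair}.

If $X\notin\cH$, then $F$ is proper, and by \ref{extend}(1) it extends to a member of $\cK$. That ultrafilter contains $X$ and no member of $\cH$, contradicting \ref{meet}.

So $X\subseteq\lim_sR_t$ for some $s\in\cK$ and some family bounded by a level of instances of a formula $\chi$. By \ref{extend}(2), extend $s$ within $\cK$ to contain $\{(t,z):R_t\subseteq\chi(M,z)\subseteq X\}$. Let $r$ be the projection of this extension to $z$.
\end{proof}

\section{Decomposing external sets}

This section does not depend on \S2. We cut an arbitrary external set into pieces on which the saturation of $M$ can be used. We do not yet control which cofinalities are involved.

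\subsection{Tame subsets}\

\begin{definition}
1) An ultrafilter is \emph{simple} if it lives on a set of cardinality $\le\theta$, or is $q_I$ for some $I$ with length in $\gr$. Let $\cP$ be the set of finite products of simple ultrafilters.

\noindent 2) A set is \emph{closed} if it is the intersection of a small family of definable sets. Finite unions of closed sets are closed. By saturation, so are their projections.

\noindent 3) $Y$ is \emph{$\mu$-tame in $X$} if every subset of $Y$ of cardinality $<\mu$ is included in a closed subset of $X$.

\noindent 4) A \emph{shape} is a pair $(v,\vartheta)$, with $v\in\cP$ and $\vartheta$ a formula. The \emph{basic sets} of this shape are the sets
\[
Y(e)=\{c:\exists b\ \forall^vt\ \vartheta(c,b,e,t)\},\qquad e\text{ from }M.
\]
\end{definition}

\begin{theorem}\label{decomp}
Every external $X$ equals $\lim_vR_t$ for some $v\in\cP$ and some external family of sets $R_t$ which are $\lambda$-tame in $X$.
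\end{theorem}

We first reduce this to covering small subsets of $X$ by basic sets.

\begin{claim}\label{piece}
Let $\mu$ be infinite, and let $F$ be a proper filter on the power set of $M^n$, closed under intersections of fewer than $\mu$ sets. Let $v$ live on a set of cardinality $<\mu$, and let $P(c,t,e)$ be external. There are finitely many positive external sets $E^l$ with this property. Whenever $\{e:\forall^vt\,P(c,t,e)\}\in F$, there is $l$ such that $\{t:P(c,t,M)\in F+E^l\}$ meets every member of $v$.
\end{claim}

\begin{proof}
Take the $E^l$ from \ref{decide}. Let $U$ be an ultrafilter inducing $v$, on a set of fewer than $\mu$ tuples. Given $c$, there is $V\in U$ such that one $E^l$ decides $P(c,t,M)$ in the same way for all $t\in V$. If the decision were negative, then by completeness some $e\in E^l$ would satisfy both $\forall^vt\,P(c,t,e)$ and $\neg P(c,t,e)$ for all $t\in V$. This is absurd, so the decision is positive.
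\end{proof}

\begin{claim}\label{unif}
Let $\mu$ be regular, with $\theta<\mu\le\lambda$. Let $X$ be external. Suppose each subset of $X$ of cardinality $<\mu$ is included in a basic subset of $X$ of one fixed shape. Then $X=\lim_vR_t$, where $v\in\cP$ lives on a set of cardinality $<\mu$, and $\langle R_t\rangle$ is an external family of sets $\mu$-tame in $X$.
\end{claim}

\begin{proof}
Let the shape be $(v_0,\vartheta)$.
\begin{enumerate}
\item[$(*)$] There are $v\in\cP$ living on a set of cardinality $<\mu$, and an external family $P_t(e)$, such that $Y(e)=\lim_vP_t(e)$ and each $P_t(e)$ is $\mu$-tame in $Y(e)$.
\end{enumerate}
[Why? Apply \ref{uc} to $Z=\{(c,b,e):\forall^{v_0}t\,\vartheta\}$, getting $k$, $Z_{\bar m}$ and $V_{\bar m}$. Let $v_0$ live on the small set $B$. Intersect the sets defined by $\bigvee_i\vartheta(c,b,e,t_i)$, as $\bar t$ ranges over the tuples from $B$ in $V_{\bar m}$. This gives a closed set between $Z_{\bar m}$ and $Z$. Hence $Y(e)$ is the $v_0^k$-limit of the sets $\{c:\exists b\,((c,b,e)\in Z_{\bar m})\}$, and each of these is included in a closed subset of $Y(e)$.

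Each simple factor of $v_0^k$ either lives on a set of cardinality $<\mu$ or is $\mu$-complete. By \ref{comm} we can move those of the second kind innermost. A limit of $\mu$-tame sets along a $\mu$-complete ultrafilter is $\mu$-tame. So we carry out these inner limits, and let $v$ be the product of the remaining factors.]

Let $F$ be the filter generated by the sets $\{e:A\subseteq Y(e)\subseteq X\}$, for $A\subseteq X$ with $|A|<\mu$. Take the sets $E^l$ from \ref{piece}, for the relation $c\in P_t(e)$. By \ref{decide}, partition each $E^l$ into positive sets $E^{l,i}$, so that every $\{e:c\in P_t(e)\}$ is decided by one of them. Let $s^{l,i}$ be an ultrafilter containing the external members of $F+E^{l,i}$. Put
\[
R_t=\bigcup_l\bigcap_i\lim\nolimits_{s^{l,i}}P_t(e).
\]
For $c\in X$, the external set $\{t:c\in R_t\}$ meets every member of $v$ by \ref{piece}. So it belongs to $v$.

On the other hand, $R_t$ is included in the union of the finitely many sets
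\[
\big\{c:\{e:c\in P_t(e)\}\in F+E^{l,i}\big\}.
\]
Fewer than $\mu$ points of such a set lie in a single $P_t(e)$ with $Y(e)\subseteq X$. So $R_t$ is $\mu$-tame in $X$.
\end{proof}

\subsection{Covering small subsets}\

\begin{claim}\label{boundary}
For every external $X$ there is $v_X\in\cP$ with this property. Every $s\in\cP$ with $X\in s$ contains a subset of $X$ of the form $\lim_{v_X}\vartheta(M,t)$, where $\vartheta$ has parameters from $M$.
\end{claim}

\begin{proof}
Otherwise choose $s_1,s_2,\dots$ in $\cP$ so that $s_n$ witnesses the failure of $v_n=s_{n-1}\otimes\dots\otimes s_1$. The sets $\lim_{v_n}\vartheta(M,t)$ form a Boolean algebra. So there is an ultrafilter $s_n^0$ which coincides with $s_n$ on this algebra and does not contain $X$. Let $s_n^1=s_n$.

By induction on $n$, all the products $s_n^{\eta(n)}\otimes\dots\otimes s_1^{\eta(1)}$ agree, where $\eta$ is $\{0,1\}$-valued. Indeed, first replace the inner $n-1$ factors by $v_n$, and then replace the outer factor by $s_n$.

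Let $X=\rho(M,e)$ with $e$ from $\gC$. The formula $\exists z\bigwedge_{i\le n}(\rho(y_i,z)\leftrightarrow\eta(i)=1)$ belongs to the product indexed by $\eta$, hence to all the products. So $\rho$ shatters $n$ points for every $n$, a contradiction.
\end{proof}

\begin{claim}\label{extract}
Let $\kappa\in\gr$, let $S\subseteq\kappa$ be unbounded, let $\langle e_j:j\in S\rangle$ be tuples of one length, and let $C\subseteq M$ be small. There are an increasing sequence $\langle\alpha_\zeta:\zeta<\kappa\rangle$ in $\kappa$ and an indiscernible sequence $\langle e'_\zeta:\zeta<\kappa\rangle$ in $M$, such that $\mathrm{tp}(e'_\zeta,C)$ is finitely satisfiable in $\{e_j:j\in S\cap[\alpha_\zeta,\alpha_{\zeta+1})\}$.
\end{claim}

\begin{proof}
Let $U$ be a uniform ultrafilter on $S$. For finite $\Delta$ and $n$, the sequence $e_{j_1},\dots,e_{j_n}$ is $\Delta$-indiscernible for $U^n$-most indices. So there is a rule which, given the previously chosen indices and any $\beta<\kappa$, picks the next index in $S\setminus\beta$ and guarantees this outcome.

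Let the $\alpha_\zeta$ enumerate a club of ordinals closed under these at most $\theta$ rules. Then any $n$ of the intervals $[\alpha_\zeta,\alpha_{\zeta+1})$ contain indices of a $\Delta$-indiscernible sequence, one index in each. Thus the demands on $\langle e'_\zeta:\zeta<\kappa\rangle$ form a consistent small type, and $M$ realizes it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decomp}]
Let $\cA$ be a family of at most $\theta$ external sets containing the given one. We take it closed under first order definitions in $M$ without parameters, and under the quantifiers $\forall^{v_Z}$ for $Z\in\cA$. Call a shape \emph{allowed} if its ultrafilter is a finite product of such $v_Z$. There are at most $\theta$ allowed shapes, and the instances of any formula are basic sets of an allowed shape.

For $X\in\cA$, say that $A$ is \emph{covered in} $X$ if it is included in a basic subset of $X$ of an allowed shape. Finite unions of covered sets are covered.
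\begin{enumerate}
\item[$(*)_1$] Fix $X\in\cA$ and an allowed shape, and let $E=\{e:Y(e)\subseteq X\}$, so $E\in\cA$. If $A'$ is covered in $E$, then $\bigcup_{e\in A'}Y(e)$ is covered in $X$. If $s\in\cP$ and $E\in s$, then $\lim_sY(e)$ is covered in $X$.
\end{enumerate}
[Why? The union of the $Y(e)$ over a basic set $\{e:\exists b'\,\forall^{v'}t'\,\vartheta'\}$ is defined by $\exists e\,b'b\ \forall^{v'}t'\,\forall^vt\,(\vartheta'\wedge\vartheta)$, so it is basic. For the second assertion, $s$ contains a set covered in $E$, by \ref{boundary}.]
\begin{enumerate}
\item[$(*)_2$] Every $A\subseteq X\in\cA$ with $|A|\le\theta$ is covered in $X$.
\end{enumerate}
[Why? Let $\chi$ be honest for $X$. For each finite $A_0\subseteq X$ choose $z(A_0)$ with $A_0\subseteq\chi(M,z(A_0))\subseteq X$. The image under $z(-)$ of a fine ultrafilter on the finite subsets of $A$ is simple. Apply $(*)_1$.]

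We claim that every small subset of every $X\in\cA$ is covered. Suppose not, and let $A\subseteq X\in\cA$ be a counterexample with $\mu=|A|$ minimal. By $(*)_2$, $\mu>\theta$.
\begin{enumerate}
\item[$(*)_3$] $\mu$ is regular.
\end{enumerate}
[Why? Let $\chi$ and $z(-)$ be as above. By minimality and $(*)_1$, $A$ is not included in a union of fewer than $\mu$ sets $\chi(M,z(A_0))$. Suppose $\mu$ is singular. Then for each $\nu<\mu$, some subset of $A$ of cardinality $<\mu$ is not included in a union of $\nu$ such sets; otherwise $\nu\cdot\cf(\mu)$ of them would suffice for $A$.

So for any $n$ we can choose $A_1,\dots,A_n\subseteq A$, each of cardinality $<\mu$, such that $A_l$ is not included in a union of $\aleph_0+\sum_{i<l}|A_i|$ such sets. As in Kuratowski's free set theorem, choose $c_n,\dots,c_1$ in this order. Take $c_l\in A_l$ outside $\chi(M,z(A_0))$ for every finite $A_0\subseteq\bigcup_{i<l}A_i\cup\{c_{l+1},\dots,c_n\}$. For $A_0\subseteq\{c_1,\dots,c_n\}$, the set $\chi(M,z(A_0))$ then cuts out exactly $A_0$. This contradicts dependence.]

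For each member of $\cA$, a single allowed shape covers all its subsets of cardinality $<\mu$. Otherwise take the union of one counterexample for each shape. So \ref{unif} applies to every member of $\cA$.

List $A=\{c_i:i<\mu\}$. Fix such a shape for $X$, let $E$ be as in $(*)_1$, and choose $e_j\in E$ with $c_i\in Y(e_j)$ for all $i<j$. The set $Z=\{(c,e):e\in E,\ c\in Y(e)\}$ is in $\cA$. By \ref{unif}, $Z=\lim_vR_t$, with $v$ living on a set of cardinality $<\mu$ and each $R_t$ $\mu$-tame in $Z$.

Apply \ref{piece} to the image under $j\mapsto e_j$ of the co-bounded filter on $\mu$. We get finitely many unbounded sets $S^l\subseteq\mu$. For each $i$ we get $l(i)$, $t_i$ and $j_i<\mu$ such that
\[
(c_i,e_j)\in R_{t_i}\quad\text{for all }j\in S^{l(i)}\setminus j_i .
\]
For $i,\beta<\mu$ choose a closed $Z_{i,\beta}\subseteq Z$ containing $(c_i,e_j)$ for all $j\in S^{l(i)}\cap[j_i,\beta)$. Let $C$ be a small set containing the $c_i$ and the parameters of all the $Z_{i,\beta}$.

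For each $l$ let $I^l=\langle e^l_\zeta:\zeta<\mu\rangle$ be given by \ref{extract} for $S^l$ and $C$. If $l=l(i)$ and $\zeta$ is large enough, then $(c_i,e^l_\zeta)\in Z_{i,\alpha_{\zeta+1}}\subseteq Z$. Thus $E\in q_{I^l}$ and $c_i\in\lim_{q_{I^l}}Y(e)$. By $(*)_1$, $A$ is covered in $X$, a contradiction.

So all small subsets of the given set are covered, and as before one shape suffices. Now apply \ref{unif} with $\mu=\lambda$.
\end{proof}

\section{The recounting}

We now allow the variables $\bar x$ of length $\varepsilon$. An external set of $\varepsilon$-tuples depends on finitely many coordinates. We write $\bu$ for an ultrafilter on such sets; it commutes with $w$ iff its projections to finitely many coordinates do. Every $p\in\bS^\varepsilon(M)$ extends to some $\bu$.

\subsection{Cofinalities and independent orders}\

\begin{definition}
$\ga(\bu)$ is the set of $\kappa\in\gr$ such that $\bu$ fails to commute with some member of $\cQ_\kappa$.
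\end{definition}

\begin{claim}\label{few}
$|\ga(\bu)|<\kappa^\varepsilon_{\ird}(T)$.
\end{claim}

\begin{proof}
For $\kappa\in\ga(\bu)$ choose $w_\kappa\in\cQ_\kappa$, a formula $\varphi_\kappa$ and $e_\kappa$ from $\gC$ such that
\[
\forall^{w_\kappa}b\ \forall^{\bu}\bar x\ \varphi_\kappa(\bar x,b,e_\kappa)\qquad\text{and}\qquad\forall^{\bu}\bar x\ \forall^{w_\kappa}b\ \neg\varphi_\kappa(\bar x,b,e_\kappa).
\]
Fix a finite $S\subseteq\ga(\bu)$ and $n<\omega$. Take variables $b_{\kappa,i}$ for $\kappa\in S$ and $i<n$. For $\eta:S\to\{0,\dots,n\}$, the ultrafilter
\[
\bigotimes_{\kappa\in S}w_\kappa^{\eta(\kappa)}\ \otimes\ \bu\ \otimes\ \bigotimes_{\kappa\in S}w_\kappa^{n-\eta(\kappa)}
\]
says that $\varphi_\kappa(\bar x,b_{\kappa,i},e_\kappa)$ holds iff $i<\eta(\kappa)$. By \ref{dual}(3), its projection to the $b_{\kappa,i}$ is $\bigotimes_{\kappa\in S}w_\kappa^n$, whatever $\eta$ is. So one choice of the $b_{\kappa,i}$ has a witness $\bar x$ for every $\eta$. By compactness there is a pattern of depth $|\ga(\bu)|$.
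\end{proof}

\subsection{The upper bound}\

Fix $\ga\subseteq\gr$ with $|\ga|\le\theta$. We apply \S2 with $\cQ=\bigcup\{\cQ_\kappa:\kappa\in\gr\setminus\ga\}$. Let $\cP_\ga$ be the set of finite products of simple ultrafilters which live on a set of cardinality $\le\theta$, or are $q_I$ with the length of $I$ in $\ga$. By \ref{comm} and \ref{dual}(3), $\cP_\ga\subseteq\cK$.

The next claim removes from Theorem \ref{decomp} all cofinalities outside $\ga$.

\begin{claim}\label{gooddecomp}
If $X$ is good, then $X=\lim_vX'_t$, where $v\in\cP_\ga$, the relation $X'=\{(c,t):c\in X'_t\}$ is good, and every $X'_t$ is $\lambda$-tame in $X$.
\end{claim}

\begin{proof}
Take $\chi$ and $r$ from Theorem \ref{honest}, and let $D=\{z:\chi(M,z)\subseteq X\}$, so $D\in r$. Apply Theorem \ref{decomp} to $D$. Since $\cP_\ga\subseteq\cK$, we can rearrange the factors to get $D=\lim_{v_1\otimes v}R_{t_1,t}$. Here $v_1$ is a product of members of $\cQ$, $v\in\cP_\ga$, and each $R_{t_1,t}$ is $\lambda$-tame in $D$.

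As $r$ commutes with $v_1$, we can fix $t_1$ such that $\{(z,t):z\in R_{t_1,t}\}\in r\otimes v$. Since $r\otimes v\in\cK$, by \ref{base} this set has a good subset $V\in r\otimes v$. Put
\[
X'_t=\bigcup\{\chi(M,z):(z,t)\in V\}.
\]
The relation $X'$ is good by Theorem \ref{honest}. If $c\in X$, then $r$-most $z$ satisfy both $\chi(c,z)$ and $\forall^vt\,((z,t)\in V)$. So $c\in\lim_vX'_t$.

Finally, a small subset of $X'_t$ is included in $\bigcup_{z\in A}\chi(M,z)$ for some small $A\subseteq R_{t_1,t}$. Choose a closed $D'$ with $A\subseteq D'\subseteq D$. Then $\bigcup_{z\in D'}\chi(M,z)$ is a closed subset of $X$. So $X'_t$ is $\lambda$-tame in $X$.
\end{proof}

\begin{theorem}\label{upper}
The types $p\in\bS^\varepsilon(M)$ which extend to some $\bu$ with $\ga(\bu)\subseteq\ga$ fall into at most $2^\theta$ classes of $\equiv_\lambda$.
\end{theorem}

\begin{proof}
\stage{A} We attach data to such a type $p$.

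The relations of $M_{[p]}$ are good, being limits along projections of $\bu$. By \ref{honest} and \ref{gooddecomp}, they lie in a family of at most $\theta$ good sets which is closed under first order definitions without parameters and under $X\mapsto X'$. The ultrafilters given by \ref{gooddecomp} for this family have at most $\theta$ simple factors altogether. Each factor either lives on a fixed $B_0$ with $|B_0|\le\theta$, or is one of $q_\xi=q_{I_\xi}$, for $\xi<\gamma\le\theta$. Let $\kappa_\xi\in\ga$ be the length of $I_\xi$.

Let $M^+$ be the expansion of $M_{[p]}$ by this family and by constants for $B_0$. We use a vocabulary of cardinality $\theta$ which does not depend on $p$. The \emph{data} consist of:
\begin{itemize}
\item the map $X\mapsto X'$, as a map on relation symbols;
\item the sequence $\langle\kappa_\xi:\xi<\gamma\rangle$, and the lengths of the tuples in each $I_\xi$;
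\item for each $n\ge0$ and $\xi_1,\dots,\xi_n<\gamma$, the set of formulas of $M^+$ which belong to $q_{\xi_1}\otimes\dots\otimes q_{\xi_n}$.
\end{itemize}
Since $|\ga|\le\theta$, there are at most $2^\theta$ possibilities.

\stage{B} We find a small set whose type is determined by the data.

Close the $\emptyset$-definable relations of $M^+$ under the quantifiers $\forall^{q_\xi}$, getting a family $\cA^*$ of at most $\theta$ external sets. Order the pairs $(\xi,i)$ with $i<\kappa_\xi$ lexicographically by $(\kappa_\xi,i,\xi)$. Each pair $(\xi,i)$ has fewer than $\kappa_\xi$ predecessors. So we can successively choose members $b_{\xi,i}$ of $I_\xi$, beyond its $i$-th place, such that
\[
Z(\bar b,b_{\xi,i})\iff\forall^{q_\xi}t\ Z(\bar b,t)
\]
for all $Z\in\cA^*$ and all tuples $\bar b$ of earlier choices.

For increasing pairs, a formula of $M^+$ then holds of $(b_{\xi_1,i_1},\dots,b_{\xi_n,i_n})$ iff it belongs to $q_{\xi_1}\otimes\dots\otimes q_{\xi_n}$. Let $B$ be the small set consisting of $B_0$ and the entries of all the $b_{\xi,i}$. The data determine its type in $M^+$, in this enumeration. Each $q_\xi$ lives on $B$. Hence for every relation $X$ of $M^+$:
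\begin{enumerate}
\item[$(*)$] $X$ is the union of the sets $X'_t$ with $t$ from $B$, and each $X'_t$ is $\lambda$-tame in $X$.
\end{enumerate}

\stage{C} Suppose $p_1,p_2$ have the same data, with expansions $M_1^+,M_2^+$ and sets $B_1,B_2$. There is an elementary map $g$ from $M_1^+$ to $M_2^+$ taking $B_1$ onto $B_2$. We show that every elementary map $f\supseteq g$ with small domain extends to any given $c$. By symmetry and the regularity of $\lambda$, this gives $p_1\equiv_\lambda p_2$.

Let $\Gamma(y)$ be the image under $f$ of the type of $c$ over $\mathrm{Dom}(f)$ in $M_1^+$. It is finitely satisfiable in some small $C\subseteq M$. Each formula of $\Gamma$ is equivalent to one of the form $X(y,a)$, with $X$ a relation symbol and $a$ from the range of $f$. By $(*)$ for $M_1^+$, there is $t$ from $B_2$ with $X'(y,a,t)\in\Gamma$. By $(*)$ for $M_2^+$, there is a closed set $K_{X,a}$ such that, in $M_2^+$,
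\[
\{c'\in C:X'(c',a,t)\}\subseteq K_{X,a}\subseteq X(M,a).
\]
Any finitely many of the sets $K_{X,a}$ have a common point in $C$. They form a small family of closed sets, so by the saturation of $M$ they all have a common point. This point realizes $\Gamma$.
\end{proof}

\subsection{The lower bound}\

\begin{definition}
$\Sp(p)$ is the set of $\kappa\in\gr$ for which there are a formula $\varphi$, an indiscernible sequence $I$ of length $\kappa$ in $M$, and a small $A\subseteq M$ including $I$, such that:
\begin{enumerate}
\item[(a)] $\varphi(\bar x,b)\in p$ for every $b$ in $I$;
\item[(b)] $\neg\varphi(\bar x,b)\in p$ for every $b$ from $M$ realizing $\Av(I,A)$.
\end{enumerate}
\end{definition}

\begin{observation}\label{sp}
1) If $p_1\equiv_\lambda p_2$, then $\Sp(p_1)=\Sp(p_2)$.

\noindent 2) If $\bu$ extends $p$, then $\Sp(p)\subseteq\ga(\bu)$.
\end{observation}

\begin{proof}
1) Given $I,A$ for $p_1$, play all of $A$ against a winning strategy, getting a map $f$. Then $f(I)$ satisfies (a) for $p_2$. Any realization of $\Av(f(I),f(A))$ can be played next, and the answer realizes $\Av(I,A)$. So (b) holds too.

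2) Clauses (a) and (b) give $\forall^{q_I}b\,\forall^{\bu}\bar x\,\varphi$ and $\forall^{q^*_I}b\,\forall^{\bu}\bar x\,\neg\varphi$. As $\bu\otimes q_I$ and $\bu\otimes q_I^*$ agree, $\bu$ cannot commute with both $q_I$ and $q_I^*$.
\end{proof}

\begin{claim}\label{lower}
If $\gb\subseteq\gr$ and $|\gb|<\kappa^\varepsilon_{\ird}(T)$, then $\Sp(p)=\gb$ for some $p\in\bS^\varepsilon(M)$.
\end{claim}

\begin{proof}
Take a pattern with formulas $\varphi_\kappa$, $\kappa\in\gb$. We find indiscernible sequences $I_\kappa=\langle b_{\kappa,i}:i<\kappa\rangle$, and tuples $\bar d_\eta$ for finite $S\subseteq\gb$ and $\eta\in\prod_{\kappa\in S}\kappa$, such that:
\begin{enumerate}
\item[(i)] for $\kappa\in S$, $\varphi_\kappa(\bar d_\eta,b_{\kappa,i})$ holds iff $i<\eta(\kappa)$;
\item[(ii)] when one coordinate of $\eta$ varies and the others are fixed, the $\bar d_\eta$ form an indiscernible sequence.
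\end{enumerate}
[Why? The pattern gives (i) with index sets $\omega$, and (i) survives passing to subsets of the index sets. By the product Ramsey theorem, any finitely many of the indiscernibility demands hold on arbitrarily large finite subsets. Apply compactness. The whole configuration is small, so we can find it inside $M$.]

Fix $S$ and an external set $Z$. The truth value of $\bar d_\eta\in Z$ is constant for all large enough $\eta$. To see this, let $\kappa=\max S$. There are fewer than $\kappa$ choices of the other coordinates, so by (ii) the truth value does not depend on $\eta(\kappa)$ beyond a common bound. Fix $\eta(\kappa)$ beyond that bound and continue downward. The eventual truth values define an ultrafilter $\bu_S$.

Let $I$ be an indiscernible sequence of length $\kappa'\in\gr\setminus\gb$. Then $\bu_S$ commutes with $q_I^*$, since it lives on a small set. If we fix the coordinates of $\eta$ at cardinals below $\kappa'$ and let the others increase, we get a $(\kappa')^+$-complete ultrafilter, and this commutes with $q_I$. Now $\bu_S$ is a limit of fewer than $\kappa'$ such ultrafilters. So it commutes with $q_I$ by \ref{comm}.

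Let $\bu$ be the limit of the $\bu_S$ along a fine ultrafilter on the finite subsets of $\gb$, and let $p$ be its type. Since $|\gb|\le\theta$, Observation \ref{comm} gives $\ga(\bu)\subseteq\gb$. So $\Sp(p)\subseteq\gb$ by \ref{sp}(2).

Conversely, let $\kappa\in\gb$, and let $A$ be a small set containing the configuration. By (i), $\varphi_\kappa(\bar x,b_{\kappa,i})\in p$ for all $i$. If $b$ realizes $\Av(I_\kappa,A)$, then $\neg\varphi_\kappa(\bar d_\eta,b)$ holds whenever $\kappa\in\mathrm{Dom}(\eta)$, so $\neg\varphi_\kappa(\bar x,b)\in p$. Hence $\kappa\in\Sp(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The lower bound follows from \ref{sp}(1) and \ref{lower}. By \ref{few}, there are at most $\mathbf n$ possible sets $\ga(\bu)$, each of cardinality at most $\theta$. So by \ref{upper} there are at most $\mathbf n\cdot2^\theta=\mathbf n+2^\theta$ classes.
\end{proof}

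\begin{proof}[Proof of Conclusion \ref{conc}]
Take $\theta=|T|$ and $\varepsilon=1$, and recall that $\kappa_{\ird}(T)\le\theta^+$. If $|\alpha|>\theta$, then $|\gr|=|\alpha|$, so $\mathbf n=|\alpha|^{<\kappa_{\ird}(T)}$. If $|\alpha|\le\theta$, both these cardinals are at most $2^\theta$. This proves (1).

An unstable theory has the order property in one variable \cite[Ch.~II]{Shc}, so $\kappa_{\ird}(T)\ge2$. Under the assumptions of (2) we therefore have $\mathbf n\ge|\alpha|\ge2^\theta$, and the two bounds coincide.

For (3), the formulas $\varphi_\xi(x,b_{\xi,2i})\wedge\neg\varphi_\xi(x,b_{\xi,2i+1})$ of a pattern of depth $\aleph_0$ would contradict strong dependence. So $\kappa_{\ird}(T)\le\aleph_0$.

In (4) we have $|\gr|=|\alpha|$. So $\mathbf n=|\alpha|^{\aleph_0}\ge2^{\aleph_0}$ in the first case, and $\mathbf n=|\alpha|$ in the second.
\end{proof}

\section{Concluding remarks}

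1) The term $2^\theta$ in Theorem \ref{main} cannot be omitted. The theory of $\theta$ independent unary predicates is stable, so $\mathbf n=1$, but it has $2^\theta$ types over the empty set. When $\mathbf n<2^\theta$, the theorem locates the number of classes only within the interval from $\mathbf n$ to $2^\theta$. We do not determine which values occur there.

\smallskip
2) For unstable strongly dependent $T$, suppose $|\alpha|>2^{|T|}$ and $\cf|\alpha|\le|T|$. Then the exact value $|\alpha|$ is strictly below the general bound $|\alpha|^{|T|}$. This applies, for example, to real closed fields, to the $p$-adic fields and to algebraically closed valued fields.

\end{document}
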